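\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Gaussian maxima with decreasing correlations]{The maximum of a Gaussian process with decreasing correlations is comparable to that of a branching random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\m}{\mathbf{m}}
\renewcommand{\qedsymbol}{Q.E.D.}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{treelem}{Tree Lemma}
\newtheorem{complem}{Comparison Lemma}

\begin{document}

\begin{abstract}
Consider a stationary Gaussian sequence of length $n$ whose correlation function $r$ is decreasing and non-negative. We prove that the distribution function of its maximum lies between two powers of the distribution function of the maximum of an explicit binary branching random walk. The powers are absolute constants, and no regularity or decay of $r$ is assumed. This determines the upper tail probabilities, and the logarithms of the lower tail probabilities, up to an absolute factor at every level.

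We deduce that the variance of the maximum always has order $\max_{m \leq n} r(m-1)/\log(2n/m)$. We also obtain a formula for the mean with the sharp leading constant, the logarithmic order of the persistence probability, and a description of Pickands' constant $H_{\alpha}$ up to a factor independent of $\alpha$. The main results hold for fields in every dimension. The proof takes an optimal second moment argument on the tree and transplants it to the given process.
\end{abstract}

\maketitle

\section{Introduction}
Motivated by problems in probabilistic number theory, Harper established the following lower bound for Gaussian tail probabilities.

\begin{theorem}[Harper~\cite{harpergp}]\label{thm:harper}
Let $Z(1),\dots,Z(n)$, $n \geq 2$, be a stationary Gaussian sequence of standard normal variables, with a decreasing and non-negative correlation function $r$. If $u \geq 1$ and $r(1)(1+2u^{-2}) \leq 1$, then $\p(\max_{i} Z(i) > u)$ is at least
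$$ \frac{n e^{-u^{2}/2}}{40u} \min\left\{1,\sqrt{\frac{1-r(1)}{u^{2}r(1)}}\right\} \prod_{j=1}^{n-1} \Phi\left(u\sqrt{1-r(j)} \left(1+O\left(\frac{1}{u^{2}(1-r(j))}\right) \right) \right), $$
where $\Phi$ is the standard normal distribution function.
\end{theorem}

The value of such a bound is its uniformity: $n$, $u$ and $r$ may all vary together. In~\cite{harperpick}, Harper strengthened it enough to disprove the conjecture that Pickands' constant $H_{\alpha}$ equals $1/\Gamma(1/\alpha)$. He also explained why the stronger bound is unlikely to be optimal, and why the method deteriorates when the sample points are very dense. This leaves the question of how large the tail probability really is, for a general decreasing non-negative $r$.

The answer is known in several special regimes. Berman~\cite{berman} showed that if $r(m)\log m \to 0$ then the maximum has the same limit law as for independent variables, and Mittal and Ylvisaker~\cite{my} treated correlations that decay regularly and more slowly. Pickands~\cite{pickands} dealt with a fixed process with $1-r(t) \sim |t|^{\alpha}$ as $u \to \infty$. For logarithmically correlated fields there is a detailed theory, see Bramson and Zeitouni~\cite{bz}, Acosta~\cite{acosta}, Madaule~\cite{madaule}, and Ding, Roy and Zeitouni~\cite{drz}. Xie~\cite{xie} has recently found the centring, and proved tightness, for a family of ``cooling'' fields. Each of these arguments is adapted to the shape of the covariance.

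In this paper we answer the question for every $r$, $n$ and $u$, up to an absolute constant factor. We can work in any dimension, and with approximate stationarity. Let $T_{n} = \{0,\dots,n-1\}^{d}$ and $\|t\| = \max_{i}|t_{i}|$. Let $r : [0,\infty) \to [0,1]$ be decreasing (always in the weak sense), with $r(0)=1$, and suppose the matrix $(r(|i-k|))_{0 \leq i,k < n}$ is positive semidefinite. Let $\{Z(t)\}_{t \in T_{n}}$ be a mean zero Gaussian field such that, for some $\kappa \geq 1$,
\begin{equation}\label{hyp}
r(\kappa\|s-t\|) \leq \E Z(s)Z(t) \leq r(\|s-t\|) \qquad \text{for all } s,t \in T_{n},
\end{equation}
and put $M = \max_{t \in T_{n}} Z(t)$. The sequences in Theorem~\ref{thm:harper} are the case $d=\kappa=1$. An isotropic field with decreasing non-negative correlations satisfies \eqref{hyp} with $\kappa = \sqrt{d}$. Unless stated otherwise, the positive constants $c,C$, and those implicit in the notations $O, \ll, \gg, \asymp$, depend {\em only on $d$ and $\kappa$}.

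Now let $L = \lfloor \log_{2} n \rfloor$, $T = T_{2^{L}}$ and $b = 2^{d}$. For $0 \leq j \leq L$ the set $T$ splits into $b^{j}$ dyadic cubes of side $2^{L-j}$, which we call the cubes of {\em generation} $j$. Define
$$ A_{-1} = 0, \qquad A_{j} = r(2^{L-j}-1), \qquad \sigma_{j}^{2} = A_{j}-A_{j-1} \qquad (0 \leq j \leq L). $$
Attach independent standard normal labels to all these cubes, write $g_{j}(t)$ for the label of the generation $j$ cube containing $t$, and set
$$ Y(t) = \sum_{j=0}^{L} \sigma_{j} g_{j}(t), \qquad M^{*} = \max_{t \in T} Y(t). $$
This is a $b$-ary branching random walk. The law of $M^{*}$ is found by performing $L+1$ one-dimensional convolutions. Indeed $\p(M^{*} \leq u) = G_{0}(u)$, where
\begin{equation}\label{rec}
G_{L+1} = \mathbf{1}_{[0,\infty)}, \qquad G_{j}(u) = \int_{\R} G_{j+1}(u - \sigma_{j}x)^{b} \, d\Phi(x).
\end{equation}

\begin{theorem}\label{thm:main}
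There are constants $0 < c \leq 1 \leq C$, depending only on $d$ and $\kappa$, such that for every field as above and every $u \in \R$,
$$ \p(M^{*} \leq u)^{C} \leq \p(M \leq u) \leq \p(M^{*} \leq u)^{c}. $$
In particular,
$$ c\,\p(M^{*} > u) \leq \p(M > u) \leq C\,\p(M^{*} > u). $$
If $\kappa=1$ and $n=2^{L}$ we may take $C=1$.
\end{theorem}

The inequalities involving $C$ are a routine application of Slepian's lemma, so the content lies in those involving $c$. For example, if $n=2^{L}$ and $r(t) = (1-\log(1+t)/\log n)_{+}$, then $Y$ is the usual homogeneous branching random walk. Its $\log\log n$ correction term and its tail estimates therefore pass to $Z$ without further calculation.

Theorem~\ref{thm:main} is precise enough to identify the size of the fluctuations of $M$, and the answer has a closed form.

\begin{theorem}\label{thm:var}
Let $v = \max_{0 \leq j \leq L} A_{j}/(j+1)$. Then
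$$ \Var M \asymp v \asymp \max_{1 \leq m \leq n} \frac{r(m-1)}{\log(2n/m)}, $$
and $\p(|M - \E M| > x\sqrt{v}) \ll e^{-cx}$ for all $x \geq 0$.
\end{theorem}

This settles, for our class of processes, the problem of quantifying {\em superconcentration} in the sense of Chatterjee~\cite{chatterjee}. For sequences with $r$ decreasing and $r(1) < 1/2$, Tanguy~\cite{tanguy} used Chatterjee's method to bound the variance by a multiple of $r(n^{a}) + 1/\log n$, for some $0<a<1$. In the logarithmic example that bound does not tend to zero, whereas the true order is $1/\log n$.

We can also solve \eqref{rec} approximately. Let $(\hat{A}_{j})_{-1 \leq j \leq L}$ be the least concave majorant of $(A_{j})_{-1 \leq j \leq L}$, and put $\hat{\sigma}_{j} = (\hat{A}_{j}-\hat{A}_{j-1})^{1/2}$, so that $\hat{\sigma}_{0}^{2}=v$. With $\gamma = \sqrt{2\log b}$, define
$$ D = \gamma \sum_{j=0}^{L} \hat{\sigma}_{j}, \qquad I(u) = \min\Bigg\{ \frac{1}{2}\sum_{j=0}^{L} (x_{j}^{2}-\gamma^{2})_{+} \; : \; x \in \R^{L+1}, \ \sum_{j=0}^{L} \hat{\sigma}_{j}x_{j} \geq u \Bigg\}. $$

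\begin{theorem}\label{thm:mean}
We have $\E M = D + O((Dv)^{1/3})$, and
$$ \p(M > u) = \exp\{-I(u) + O(u^{2/3})\} \qquad \text{for all } u \geq 1. $$
\end{theorem}

For stationary processes, the Dudley--Fernique theorem determines $\E M$ up to a constant factor. Theorem~\ref{thm:mean} gives $\E M \sim D$ whenever the standard deviation of $M$ is small compared with its mean. On trees with a fixed variance profile the concave majorant is familiar from the generalised random energy model (see Bovier and Kurkova~\cite{bk}). Corrections as large as our error term for the mean do occur when the variances decrease smoothly (see~\cite{fz,mz,mallein}).

\vspace{12pt}
We give three applications. The first is a necessary and sufficient condition for tightness.

\begin{corollary}\label{cor:tight}
Let $X$ be a continuous mean zero Gaussian field on $[0,1]^{d}$ with covariance $K(|s-t|)$, where $K$ is decreasing and non-negative and $|\cdot|$ is the Euclidean norm. Then
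$$ \Var\big(\sup X\big) \asymp \sup_{0 < t \leq 1} \frac{K(t)}{\log(2/t)}, $$
with constants depending only on $d$. For any family of such fields, the variables $\sup X - \E\sup X$ are tight if and only if the right hand side is bounded.
\end{corollary}

The second concerns persistence. Dembo and Mukherjee~\cite{dm} found the following order of magnitude for one-parameter processes with regularly varying correlations.

\begin{corollary}\label{cor:pers}
Assume \eqref{hyp} with $r(1)<1$, and let $R = \sum_{t \in T_{n}} r(\|t\|)$. Then
$$ -\log \p(M \leq 0) \asymp \frac{n^{d}\log(2R)}{R}, $$
where the constants may also depend on $r(1)$.
\end{corollary}

Lastly, recall Pickands' theorem~\cite{pickands}: a stationary Gaussian process with mean zero and covariance $e^{-|t|^{\alpha}}$, $0<\alpha \leq 2$, satisfies $\p(\sup_{[0,1]} Z > u) \sim H_{\alpha}u^{2/\alpha}\Phi(-u)$ as $u \to \infty$.

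\begin{corollary}\label{cor:pick}
Let $Z$ be a continuous stationary Gaussian process on $[0,1]$, with mean zero, variance one, and decreasing non-negative correlation function $r$. Let $Y_{\infty}$ be the mean zero, variance one Gaussian process on the dyadic rationals of $[0,1)$ with $\E Y_{\infty}(s)Y_{\infty}(t) = r(2^{-j})$ for $s \neq t$, where $2^{-j}$ is the length of the shortest half-open dyadic interval containing $s$ and $t$. Then
$$ \p(\sup Y_{\infty} \leq u) \leq \p(\sup Z \leq u) \leq \p(\sup Y_{\infty} \leq u)^{c} \qquad \text{for all } u \in \R, $$
with $c>0$ absolute. In particular, if $r(t) = e^{-t^{\alpha}}$ then every limit point of
$$ \frac{\p(\sup Y_{\infty} > u)}{u^{2/\alpha}\Phi(-u)}, \qquad u \to \infty, $$
lies between $H_{\alpha}$ and $H_{\alpha}/c$.
\end{corollary}

\vspace{12pt}
The difficulty in Theorem~\ref{thm:main} is that neighbouring points on opposite sides of a dyadic boundary can be strongly correlated for $Z$, and nearly independent for $Y$. Deleting the points near the boundaries costs a constant factor at each of $L$ scales. The usual remedy is a second moment argument with a barrier designed for the covariance at hand, but for arbitrary $r$ we do not know what barrier to choose.

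We avoid choosing one. By work of Lyons~\cite{lyons} and of Pemantle and Peres~\cite{pp}, on a tree there is always {\em some} weighting of the paths for which the second moment method loses at most a factor 2. We show that {\em every} weighting can be moved to a suitable Euclidean field while increasing the second moment by only a bounded factor. The idea of using sharp second moment bounds to pass between trees and Euclidean space appears in Peres's work~\cite{peres} on Brownian paths, and comparing Gaussian fields with branching random walks is central to~\cite{bz}. The new steps are Comparison Lemmas 1--3 below. The method does not identify the constant factors, so it yields neither limit laws nor exact values of $H_{\alpha}$.

Theorem~\ref{thm:main} is proved in \S 2, Theorems~\ref{thm:var} and~\ref{thm:mean} in \S 3, and the corollaries in \S 4. Two known facts about trees are proved in the appendix.

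\section{Proof of Theorem 2}

\subsection{Outline and first reductions}
Slepian's lemma~\cite{slepian} says that if $X,X'$ are mean zero Gaussian vectors with the same variances, and $\E X_{i}X_{k} \leq \E X_{i}'X_{k}'$ for all $i,k$, then $\p(\max X_{i} \leq u) \leq \p(\max X_{i}' \leq u)$. Comparing with independent copies, it follows that when all correlations are non-negative,
\begin{equation}\label{assoc}
\p\Big(\max_{Q_{1} \cup \dots \cup Q_{J}} X \leq u\Big) \geq \prod_{i=1}^{J} \p\Big(\max_{Q_{i}} X \leq u\Big)
\end{equation}
for any index sets $Q_{i}$. Write $s \wedge t$ for the last generation in which $s$ and $t$ share a cube, so that $\E Y(s)Y(t) = A_{s \wedge t}$.

We first prove the easy half of the theorem. Let $h = \lceil \log_{2}\kappa \rceil$ and $L' = (L-h)_{+}$. The set $T_{n}$ is a union of at most $b^{h+1}$ translates of $T_{2^{L'}}$, and one suffices if $\kappa=1$ and $n=2^{L}$. If the smallest dyadic cube containing two distinct points $s,t \in T_{2^{L'}}$ has side $2^{k}$, then
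$$ r(\kappa\|s-t\|) \geq r(2^{k+h}-1) = \E Y(2^{h}s)Y(2^{h}t). $$
So on each translate, $Z$ stays below $u$ with probability at least $\p(M^{*} \leq u)$. By \eqref{assoc} we get $\p(M \leq u) \geq \p(M^{*} \leq u)^{C}$.

For the other half we may restrict $Z$ to $T$, so {\em until \S 2.6 we assume that $n=2^{L}$}. We treat the two tails separately.

\begin{proposition}\label{prop:upper}
There is $c_{1} = c_{1}(d) > 0$ such that $\p(M>u) \geq c_{1}\p(M^{*}>u)$ for all $u$.
\end{proposition}

\begin{proposition}\label{prop:lower}
Let $\mu_{j}$ be the median of the maximum of $Y$ over a cube of generation $j$, and put
$$ \bar{\sigma}^{2} = \sum_{j=0}^{L} b^{-j}\sigma_{j}^{2}, \qquad V(u) = \min_{0 \leq j \leq L}\left( b^{j} + \frac{(\mu_{j}-u)_{+}^{2}}{\bar{\sigma}^{2}} \right). $$
Then $\p(M^{*} \leq u) \geq e^{-2V(u)}$ for all $u$. Moreover there is $V_{0} = V_{0}(d)$ such that $\p(M \leq u) \leq e^{-cV(u)}$ whenever $V(u) \geq V_{0}$.
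\end{proposition}

Most of the work is in Proposition~\ref{prop:upper}, which is trivial if $L=0$. We shall raise the correlations of $Z$ to a mixture of Gaussian kernels, replace Euclidean distance by tree distance in those kernels, and then undo the effect of raising the correlations. The last two steps use the following form of the result of Lyons, Pemantle and Peres.

\begin{treelem}\label{tree1}
Attach independent random vectors (labels) to the dyadic cubes of $T$, with laws depending only on the generation. Let $g(t)$ be the list of labels of the $L+1$ cubes containing $t$. Let $B$ be a Borel set, and $p = \p(g(t) \in B \text{ for some } t \in T)$. Then there is a Borel function $F$ with values in $[0,1]$, vanishing outside $B$, such that
$$ S = \sum_{t \in T} F(g(t)) \qquad \text{satisfies} \qquad \E S = p, \quad \E S^{2} \leq 2p. $$
\end{treelem}

In this setting we regard functions of the list $g$ as elements of $L^{2}$ of its law. Let $E_{j}$ denote conditional expectation given the labels of generations at most $j$, with $E_{j}$ the identity for $j \geq L$ and with the convention $E_{-1}=0$. Put $\Delta_{j} = E_{j}-E_{j-1}$. For any $F,F' \in L^{2}$,
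\begin{equation}\label{pair}
\E F(g(s))F'(g(t)) = \langle E_{s \wedge t}F, E_{s \wedge t}F' \rangle = \sum_{j=0}^{s \wedge t} \langle \Delta_{j}F, \Delta_{j}F' \rangle .
\end{equation}
The proportion of pairs $(s,t)$ with $s \wedge t \geq j$ is $b^{-j}$, and therefore
\begin{equation}\label{energy}
\E \Big(\sum_{t \in T} F(g(t))\Big)^{2} = |T|^{2}\sum_{j=0}^{L} b^{-j}\|\Delta_{j}F\|_{2}^{2} = |T|^{2}\Big(1-\frac{1}{b}\Big)\sum_{j=0}^{\infty} b^{-j}\|E_{j}F\|_{2}^{2}.
\end{equation}

We shall also make repeated use of the bound
\begin{equation}\label{step}
r(x) \leq \sum_{i=0}^{L} \sigma_{i}^{2}\,\mathbf{1}\{x < 2^{L-i+1}\} \qquad (0 \leq x < 2^{L+1}).
\end{equation}
To see this, note that the right side equals $A_{i}$, where $i$ is the largest index whose indicator is non-zero. Either $i=L$ and $A_{i}=1$, or else $x \geq 2^{L-i}$ and $r(x) \leq A_{i}$.

\subsection{A smooth majorant for the correlations}
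Put $\rho = 2^{-1/2}$.

\begin{complem}\label{comp1}
There exist an integer $q = q(d) \geq 0$ and a probability measure $\nu$ on $[0,\infty)$ such that $\tilde{r}(x) = \int e^{-\lambda x^{2}} d\nu(\lambda)$ satisfies
\begin{align}
r(\|s-t\|) &\leq \tilde{r}(|s-t|) && (s,t \in T), \label{maj1} \\
\tilde{r}(2^{L-1-j}) &\leq \sum_{i=0}^{L} \sigma_{i}^{2}\rho^{(i-j-q)_{+}} && (0 \leq j < L). \label{maj2}
\end{align}
\end{complem}

\begin{proof}
By the Carath\'eodory--Toeplitz theorem on positive semidefinite Toeplitz matrices, there is a probability measure $\omega$ on $[0,\pi]$ with $r(k) = \int \cos(k\xi)\, d\omega(\xi)$ for $k = 0,\dots,n-1$. For $1 \leq m \leq n$ let $N_{m}$ be the difference of two independent uniform elements of $\{1,\dots,m\}$. Then $|N_{m}| \leq m-1$, each value of $N_{m}$ has probability at most $1/m$, and
$$ \E r(|N_{m}|) = \int \phi_{m}\, d\omega, \qquad \text{where } \phi_{m}(\xi) = \E\cos(N_{m}\xi) = \left(\frac{\sin(m\xi/2)}{m\sin(\xi/2)}\right)^{2}. $$
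There is an absolute constant $0<\epsilon \leq 1$ such that
\begin{equation}\label{fejer}
\big(1-(m-1)^{2}\xi^{2}\big)_{+} \leq \phi_{m}(\xi) \leq \frac{1}{1+\epsilon^{2}(m-1)^{2}\xi^{2}} \qquad (0 \leq \xi \leq \pi).
\end{equation}
The lower bound holds since $\phi_{m} \geq 0$ and $\cos x \geq 1-x^{2}$. For the upper bound we may assume $m \geq 2$. If $m\xi > 2\pi$, it follows from $\phi_{m}(\xi) \leq (\pi/(m\xi))^{2}$. If $m\xi \leq 2\pi$, it follows from $1-\phi_{m}(\xi) \gg m^{2}\xi^{2}$, which holds because $\p(m/4 \leq |N_{m}| \leq m/2) \gg 1$.

Define
$$ \tilde{r}(x) = \int \frac{d\omega(\xi)}{1+\epsilon^{2}x^{2}\xi^{2}/d}. $$
This has the required form, as $(1+y)^{-1} = \int_{0}^{\infty} e^{-zy}e^{-z}dz$. Taking $m-1 = \|s-t\|$, and using that $r$ and $\tilde{r}$ are decreasing, we obtain \eqref{maj1}:
$$ r(m-1) \leq \E r(|N_{m}|) \leq \tilde{r}(\sqrt{d}\,(m-1)) \leq \tilde{r}(|s-t|). $$

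For \eqref{maj2}, let $U$ be uniform on $[0,1]$. The quantity $\E(1-U^{2}z^{2})_{+}$ equals $1-z^{2}/3$ for $0 \leq z \leq 1$ and $2/(3z)$ for $z \geq 1$, so it is always at least $1/(1+z^{2})$. Put $y = \epsilon 2^{L-1-j}/\sqrt{d}$, and let $N$ be distributed as $N_{m}$ with the random index $m = \lfloor yU \rfloor + 1 \leq n$. By the lower bound in \eqref{fejer}, and then \eqref{step},
$$ \tilde{r}(2^{L-1-j}) = \int \frac{d\omega(\xi)}{1+y^{2}\xi^{2}} \leq \E r(|N|) \leq \sum_{i=0}^{L} \sigma_{i}^{2}\,\p(|N| < 2^{L-i+1}). $$
For $a \geq 1$ we have
$$ \p(|N|<a) \leq \E\min\{1, 3a/(yU)\} \leq \min\{1, \sqrt{12a/y}\}. $$
When $a = 2^{L-i+1}$ this is at most $\rho^{(i-j-q)_{+}}$, provided $2^{q} \geq 48\sqrt{d}/\epsilon$.
\end{proof}

\subsection{From Euclidean distance to tree distance}
The next lemma is one-dimensional. For $s,t \in \{0,\dots,n-1\}$ define $\delta(s,t) = 2^{L-1-(s \wedge t)}$ if $s \neq t$, and $\delta(t,t)=0$.

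\begin{complem}\label{comp2}
Let $\lambda_{1},\dots,\lambda_{K} \geq 0$. Let $X$ and $X'$ be mean zero Gaussian processes on $\{0,\dots,n-1\}$ with values in $\R^{K}$, each having independent components, and with
$$ \E X_{k}(s)X_{k}(t) = e^{-\lambda_{k}(s-t)^{2}}, \qquad \E X_{k}'(s)X_{k}'(t) = e^{-\lambda_{k}\delta(s,t)^{2}}. $$
Then for every Borel set $B \subseteq \R^{K}$,
$$ \p(X(t) \in B \text{ for some } t) \gg \p(X'(t) \in B \text{ for some } t), $$
with an absolute implied constant.
\end{complem}

\begin{proof}
For $\lambda \geq 0$ define non-negative numbers $\pi_{0}(\lambda),\dots,\pi_{L}(\lambda)$, with sum 1, by
$$ \pi_{0}(\lambda) + \dots + \pi_{j}(\lambda) = \exp(-\lambda 4^{L-1-j}) \qquad (0 \leq j<L). $$
We can realise $X_{k}'(t) = \sum_{j} \sqrt{\pi_{j}(\lambda_{k})}\, g_{j,k}(t)$, using standard normal labels in $\R^{K}$ on the dyadic intervals. Let $p$ be the probability that $X'$ visits $B$; we may assume $p>0$. Let $F$ and $S$ be given by Tree Lemma~\ref{tree1} for this event. Define
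$$ f(x) = \E\big(F(g(t)) \mid X'(t)=x\big), \qquad \tilde{S} = \sum_{t} f(X(t)). $$
We may take $f$ to be non-negative and to vanish outside $B$. Both $X(t)$ and $X'(t)$ are standard normal in $\R^{K}$, so $\E\tilde{S} = p$. Since $\p(\tilde{S}>0) \geq p^{2}/\E\tilde{S}^{2}$, it suffices to prove that $\E\tilde{S}^{2} \ll \E S^{2}$.

Let $h_{\m}$, $\m \in \Z_{\geq 0}^{K}$, be the orthonormal Hermite polynomials on $\R^{K}$. Write $f = \sum \hat{f}(\m)h_{\m}$ and $\Lambda_{\m} = \sum_{k} m_{k}\lambda_{k}$. By Mehler's formula, $\E h_{\m}(X(s))h_{\m'}(X(t))$ vanishes for $\m \neq \m'$ and equals $e^{-\Lambda_{\m}(s-t)^{2}}$ for $\m=\m'$. Hence
\begin{equation}\label{euclid}
\E\tilde{S}^{2} = \sum_{\m} \hat{f}(\m)^{2} \sum_{s,t} e^{-\Lambda_{\m}(s-t)^{2}}.
\end{equation}

Next let $\tilde{h}_{\m}$ denote $h_{\m}(X'(t))$, viewed as a function of $g(t)$. Mehler's formula for $X'$, together with \eqref{pair}, shows that for each fixed $j$ the functions $\Delta_{j}\tilde{h}_{\m}$ are mutually orthogonal, with $\|\Delta_{j}\tilde{h}_{\m}\|_{2}^{2} = \pi_{j}(\Lambda_{\m})$. By Bessel's inequality we can therefore write
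$$ \hat{f}(\m) = \langle F, \tilde{h}_{\m} \rangle = \sum_{j=0}^{L} \langle \Delta_{j}F, \Delta_{j}\tilde{h}_{\m} \rangle = \sum_{j=0}^{L} \sqrt{\pi_{j}(\Lambda_{\m})}\, a_{j,\m}, $$
where $\sum_{\m} a_{j,\m}^{2} \leq \|\Delta_{j}F\|_{2}^{2}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\hat{f}(\m)^{2} \leq \Big(\sum_{j} 2^{j}\pi_{j}(\Lambda_{\m})\Big)\Big(\sum_{j} 2^{-j}a_{j,\m}^{2}\Big).
\end{equation}

For $j \geq 1$ we have $\pi_{j}(\Lambda) \leq \min\{1,\Lambda 4^{L-j}\}$. So for every $\Lambda \geq 0$,
$$ \sum_{j} 2^{j}\pi_{j}(\Lambda) \ll 1 + n\min\{1,\sqrt{\Lambda}\}, \qquad \sum_{s,t} e^{-\Lambda(s-t)^{2}} \leq n\min\{n, 1+\sqrt{\pi/\Lambda}\}. $$
The product of these two quantities is $O(n^{2})$, uniformly in $\Lambda$. Combining this with \eqref{euclid}, \eqref{cs} and \eqref{energy}, we find
$$ \E\tilde{S}^{2} \ll n^{2}\sum_{j} 2^{-j}\sum_{\m} a_{j,\m}^{2} \leq n^{2}\sum_{j} 2^{-j}\|\Delta_{j}F\|_{2}^{2} = \E S^{2}, $$
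as required.
\end{proof}

Because $K$ and $B$ are arbitrary, we can apply this lemma in $d$ dimensions one coordinate at a time. With $\nu$ as in Comparison Lemma~\ref{comp1}, and $0 \leq i \leq d$, let $Z^{(i)}$ be the mean zero Gaussian field on $T$ with covariance
$$ \int \prod_{l \leq i} e^{-\lambda\delta(s_{l},t_{l})^{2}} \prod_{l>i} e^{-\lambda(s_{l}-t_{l})^{2}} \, d\nu(\lambda). $$
We claim that
\begin{equation}\label{tensor}
\p(\max Z^{(0)} > u) \gg \p(\max Z^{(d)} > u).
\end{equation}
All of these maxima have continuous distributions, so by weak approximation we may assume that $\nu$ has finitely many atoms $\lambda_{k}$, of masses $\nu_{k}$. Fix $1 \leq i \leq d$, and write $t'$ for $t$ with its $i$-th coordinate deleted. When $\lambda=\lambda_{k}$, the product of the factors with $l \neq i$ is a positive semidefinite kernel, so it equals a finite sum $\sum_{e} w_{k,e}(s')w_{k,e}(t')$. Thus we can realise
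$$ Z^{(i-1)}(t) = \sum_{k,e} \sqrt{\nu_{k}}\, w_{k,e}(t')X_{k,e}(t_{i}), \qquad Z^{(i)}(t) = \sum_{k,e} \sqrt{\nu_{k}}\, w_{k,e}(t')X_{k,e}'(t_{i}), $$
where $X,X'$ are as in Comparison Lemma~\ref{comp2}, and the component $(k,e)$ has parameter $\lambda_{k}$. These fields exceed $u$ exactly when $X$ and $X'$, respectively, visit the set
$$ B = \Big\{x : \max_{t'} \sum_{k,e} \sqrt{\nu_{k}}\, w_{k,e}(t')x_{k,e} > u\Big\}. $$
So $\p(\max Z^{(i-1)}>u) \gg \p(\max Z^{(i)}>u)$, and \eqref{tensor} follows.

\subsection{Proof of Proposition 1}
The right side of \eqref{maj2} is larger than $A_{j}$, because each generation contributes some correlation at all larger distances. We now show that this changes tail probabilities by at most a constant factor. The inequality \eqref{hyper} below is in the spirit of Samorodnitsky's bounds~\cite{sam} for norms of noisy functions on the discrete cube.

\begin{complem}\label{comp3}
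Let $q = q(d)$ be as above, and let $Y'$ be the mean zero Gaussian field on $T$ with covariance $\sum_{i=0}^{L} \sigma_{i}^{2}\rho^{(i-(s \wedge t)-q)_{+}}$. Then $\p(\max Y' > u) \gg \p(M^{*}>u)$ for all $u$.
\end{complem}

\begin{proof}
Any non-negative increasing function of $s \wedge t$ is the covariance of a branching random walk. So we can write $Y' = \sum_{i} \sigma_{i}g_{i}'$, where the $g_{i}'$ are independent Gaussian fields with covariances $\rho^{(i-(s \wedge t)-q)_{+}}$. For each $t$, both $g(t) = (g_{i}(t))_{i}$ and $g'(t) = (g_{i}'(t))_{i}$ are standard normal in $\R^{L+1}$. Take $F$ and $S$ from Tree Lemma~\ref{tree1}, with $B = \{x : \sum \sigma_{i}x_{i} > u\}$, and put $S' = \sum_{t} F(g'(t))$. Then $\E S' = \E S$, and $S'>0$ implies $\max Y'>u$. As before, it suffices to show that $\E (S')^{2} \ll \E S^{2}$.

Let $P_{j}$ be the operator that replaces each coordinate $x_{i}$ with $i>j$ by $\sqrt{\rho}\,x_{i} + \sqrt{1-\rho}\,\xi_{i}$, and averages over independent standard normal $\xi_{i}$. For $j \geq 0$ define
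$$ e_{j} = \|E_{j}F\|_{2}^{2}, \qquad e_{j}' = \|P_{j}P_{j+1}\cdots P_{L-1}F\|_{2}^{2}, $$
so that $e_{j} = e_{j}' = \|F\|_{2}^{2}$ for $j \geq L$. In the second expression, coordinate $i$ is acted on $(i-j)_{+}$ times. It follows that $\E F(g'(s))F(g'(t)) = e'_{(s \wedge t)+q}$.

Let $\eta = 2\rho/(1+\rho) \in (0,1)$. We claim that
\begin{equation}\label{hyper}
e_{j}' \leq e_{j}^{1-\eta}(e_{j+1}')^{\eta} \qquad (j \geq 0).
\end{equation}
We may assume $j<L$. Put $\tilde{F} = P_{j+1}\cdots P_{L-1}F$, which is non-negative and satisfies $E_{j}\tilde{F} = E_{j}F$. Fix the coordinates $i \leq j$, and take norms in the remaining ones. Nelson's hypercontractive inequality~\cite{nelson} and H\"older's inequality give
$$ \|P_{j}\tilde{F}\|_{2} \leq \|\tilde{F}\|_{1+\rho} \leq \|\tilde{F}\|_{1}^{1-\eta}\|\tilde{F}\|_{2}^{\eta}. $$
In other words $E_{j}[(P_{j}\tilde{F})^{2}] \leq (E_{j}F)^{2(1-\eta)}(E_{j}[\tilde{F}^{2}])^{\eta}$. Taking expectations and using H\"older's inequality again proves \eqref{hyper}.

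Now let $\Sigma = \sum_{j \geq 0} b^{-j}e_{j}$ and $\Sigma' = \sum_{j \geq 0} b^{-j}e_{j}'$, which are finite. By \eqref{hyper} and H\"older's inequality, $\Sigma' \leq \Sigma^{1-\eta}(b\Sigma')^{\eta}$, and so $\Sigma' \ll \Sigma$. Counting pairs as in \eqref{energy},
$$ \E (S')^{2} = |T|^{2}\Big(1-\frac{1}{b}\Big)\sum_{j \geq 0} b^{-j}e_{j+q}' \leq b^{q}|T|^{2}\Sigma' \ll |T|^{2}\Sigma \ll \E S^{2}, $$
which proves the lemma.
\end{proof}

We can now deduce Proposition~\ref{prop:upper}. The fields $Z$, $Z^{(0)}$, $Z^{(d)}$ and $Y'$ all have variance one. By \eqref{hyp} and \eqref{maj1}, the covariances of $Z$ are at most those of $Z^{(0)}$. If $s \neq t$ then $\max_{l}\delta(s_{l},t_{l}) = 2^{L-1-(s \wedge t)}$, so by \eqref{maj2} the covariances of $Z^{(d)}$ are at most those of $Y'$. Slepian's lemma, \eqref{tensor} and Comparison Lemma~\ref{comp3} now give
\begin{align*}
\p(M>u) \geq \p(\max Z^{(0)}>u) &\gg \p(\max Z^{(d)}>u) \\
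&\geq \p(\max Y'>u) \gg \p(M^{*}>u),
\end{align*}
with constants depending only on $d$. \qed

\subsection{Proof of Proposition 2}
We shall apply Proposition~\ref{prop:upper} on many separated cubes at once. To handle their dependence we use a sprinkled decoupling inequality, of the kind studied by Muirhead~\cite{muirhead}.

\begin{complem}\label{comp4}
Let $Q_{1},\dots,Q_{J}$ be disjoint subsets of $T$, and suppose that $0 \leq \E Z(s)Z(t) \leq R_{ik}$ whenever $s \in Q_{i}$, $t \in Q_{k}$ and $i \neq k$. Then for any $a>0$,
$$ \p(M \leq u) \leq \exp\Big\{ -\frac{1}{2}\sum_{i} \p\big(\max_{Q_{i}} Z > u+a\big) + \frac{1}{2a^{2}}\sum_{i \neq k} R_{ik} \Big\}. $$
\end{complem}

\begin{proof}
Let $f_{i}(z) = \min\{1, (\max_{Q_{i}} z - u)_{+}/a\}$. This depends only on the coordinates in $Q_{i}$, and $\sum_{s}|\partial_{s}f_{i}| \leq 1/a$ almost everywhere. Both properties survive mollification, so we may calculate as if the $f_{i}$ were smooth. Let $Z^{\perp}$ be independent of $Z$, with the same law as $Z$ on each $Q_{i}$, and with its restrictions to different $Q_{i}$ independent. For $0 \leq x \leq 1$ put
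$$ Z_{x} = \sqrt{x}\,Z + \sqrt{1-x}\,Z^{\perp}, \qquad \Psi(x) = \E e^{-\sum_{i} f_{i}(Z_{x})}. $$
Gaussian integration by parts gives
$$ \Psi'(x) = \frac{1}{2}\sum_{i \neq k}\sum_{s \in Q_{i},\, t \in Q_{k}} \E[Z(s)Z(t)]\; \E\Big[\big(\partial_{s}f_{i}\,\partial_{t}f_{k}\,e^{-\sum_{l} f_{l}}\big)(Z_{x})\Big] \leq \frac{\Psi(x)}{2a^{2}}\sum_{i \neq k} R_{ik}. $$
Finally $\p(M \leq u) \leq \Psi(1)$, while $\Psi(0) \leq \prod_{i}\big(1-\frac{1}{2}\p(\max_{Q_{i}} Z > u+a)\big)$ by independence.
\end{proof}

We turn to the first assertion of Proposition~\ref{prop:lower}. By \eqref{assoc} we have $\p(M^{*} \leq \mu_{j}) \geq 2^{-b^{j}}$. The average $\bar{Y}$ of $Y$ over $T$ satisfies $\E\bar{Y}^{2} = \E\bar{Y}Y(t) = \bar{\sigma}^{2}$ for every $t$. So for $a \geq 0$, weighting by $\exp(-a\bar{Y}/\bar{\sigma}^{2} - a^{2}/(2\bar{\sigma}^{2}))$ lowers the whole field by $a$. This weight has second moment $e^{a^{2}/\bar{\sigma}^{2}}$, and the Cauchy--Schwarz inequality gives
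$$ 4^{-b^{j}} \leq \p(M^{*} \leq \mu_{j})^{2} \leq \p(M^{*} \leq \mu_{j}-a)\,e^{a^{2}/\bar{\sigma}^{2}}. $$
Taking $a = (\mu_{j}-u)_{+}$ and optimising over $j$, we get $\p(M^{*} \leq u) \geq e^{-2V(u)}$.

For the second assertion let $V_{0} \geq 2$ be a large constant, and suppose $V = V(u) \geq V_{0}$. Let $j \leq L$ be maximal subject to $b^{j} \leq V/V_{0}$, and put $a = \mu_{j}-u$. The definition of $V$ shows that $a>0$ and
$$ a^{2}/\bar{\sigma}^{2} \geq V-b^{j} \geq V/2 \geq V_{0}b^{j}/2. $$

If $j=L$ then $\mu_{j}=0$, so $u=-a$. By \eqref{hyp} and \eqref{step}, the average $\bar{Z}$ of $Z$ over $T$ has variance $\ll b^{-L}\sum_{l}\sigma_{l}^{2}b^{L-l} = \bar{\sigma}^{2}$. Hence $\p(M \leq u) \leq \p(\bar{Z} \leq -a) \leq e^{-cV}$.

If $j<L$, let $m = 2^{L-j}$, and take for the $Q_{i}$ those cubes $2mi + T_{m}$, $i \in \Z^{d}$, that lie in $T$. There are $J \geq b^{j-1}$ of them. The branching random walk associated with the restriction of $Z$ to $Q_{i}$ has the law of $Y$ restricted to a cube of generation $j$. So Proposition~\ref{prop:upper} gives $\p(\max_{Q_{i}} Z > u+a) \geq c_{1}/2$. We may take $R_{ik} = r(m\|i-k\|)$, and then \eqref{step} shows that for each $i$,
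$$ \sum_{k \neq i} R_{ik} \leq \sum_{l=0}^{L} \sigma_{l}^{2}\,\#\{k \in \Z^{d} : 0 < \|k\| < 2^{j-l+1}\} \ll b^{j}\bar{\sigma}^{2} \ll \frac{a^{2}}{V_{0}}. $$
If $V_{0}$ is large enough in terms of $d$, Comparison Lemma~\ref{comp4} yields $\p(M \leq u) \leq e^{-c_{1}J/8}$. The maximality of $j$ gives $J \geq V/(b^{2}V_{0})$, which finishes the proof. \qed

\subsection{Completing the proof}
Let $n$ be arbitrary again. The two propositions remain true, since enlarging $T$ to $T_{n}$ only increases $M$. If $V(u) \geq V_{0}$, then Proposition~\ref{prop:lower} gives $\p(M \leq u) \leq \p(M^{*} \leq u)^{c/2}$. Otherwise $\p(M^{*} \leq u) \geq e^{-2V_{0}}$, and Proposition~\ref{prop:upper} gives
$$ -\log\p(M^{*} \leq u) \ll \p(M^{*}>u) \ll \p(M>u) \leq -\log\p(M \leq u). $$
This proves the first display in Theorem~\ref{thm:main}. The second follows, because $1-x^{c} \geq c(1-x)$ and $1-x^{C} \leq C(1-x)$ for $0 \leq x \leq 1$. \qed

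Since $V(u) \geq 1$, we have also shown that
\begin{equation}\label{lowertail}
1 - \log\p(M \leq u) \asymp V(u) \qquad \text{for all } u \in \R.
\end{equation}

\section{Proofs of Theorems 3 and 4}

\subsection{Proof of Theorem 3}
First we compare the two expressions for the variance. Taking $m = 2^{L-j}$ shows that $v \ll \max_{m} r(m-1)/\log(2n/m)$. Conversely, given $m$, \eqref{step} supplies an index $i$ with $r(m-1) \leq A_{i}$ and $m \leq 2^{L-i+1}$. Then $i+1 \ll \log(2n/m)$, so $r(m-1)/\log(2n/m) \ll v$.

Say that a distribution function $G$ is {\em steeper} than another one $\tilde{G}$ if
$$ G(x) > \tilde{G}(y) \quad \Longrightarrow \quad G(x+z) \geq \tilde{G}(y+z) \ \text{ for all } z \geq 0. $$
The next lemma is a discrete version of the comparison principle of Kolmogorov, Petrovskii and Piskunov. See Bramson~\cite{bramson}, Lewis and Thompson~\cite{lt}, and, for branching random walks, Bachmann~\cite{bachmann}.

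\begin{treelem}\label{tree2}
The function $\mathbf{1}_{[0,\infty)}$ is steeper than every distribution function. If $G$ is steeper than $\tilde{G}$, this remains so after the same step of the recursion \eqref{rec} is applied to both.
\end{treelem}

{\em The upper bound.} Let $\beta = 1/(2\sqrt{v})$ and $W = b^{-L}\sum_{t \in T} e^{\beta Y(t)-\beta^{2}/2}$. Then $\E W = 1$ and
$$ \E W^{2} \leq \sum_{j=0}^{L} b^{-j}e^{\beta^{2}A_{j}} \leq \sum_{j \geq 0} 2^{-j}e^{(j+1)/4} \leq 4. $$
Run the recursion \eqref{rec} starting from $\tilde{G}_{L+1}(x) = \exp(-b^{-L-1}e^{-\beta x-\beta^{2}/2})$. The outcome is
$$ \tilde{G}_{0}(x) = \E\prod_{t \in T}\tilde{G}_{L+1}(x-Y(t))^{b} = \E\exp(-e^{-\beta x}W), $$
and $G_{0}$ is steeper than $\tilde{G}_{0}$ by Tree Lemma~\ref{tree2}. The moments of $W$ give
$$ e^{-\beta x} - 2e^{-2\beta x} \leq 1-\tilde{G}_{0}(x) \leq e^{-\beta x}. $$
Choose $\mu$ with $G_{0}(\mu) = 8/9$, and $y$ with $e^{-\beta y} = 1/4$. Then $\tilde{G}_{0}(y) \leq 7/8 < G_{0}(\mu)$, and therefore
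\begin{equation}\label{righttail}
\p(M^{*} > \mu+z) \leq 1-\tilde{G}_{0}(y+z) \leq \tfrac{1}{4}e^{-z/(2\sqrt{v})} \qquad (z \geq 0).
\end{equation}
By Theorem~\ref{thm:main}, $\p(M>\mu+z) \ll e^{-z/(2\sqrt{v})}$ as well, and also $\p(M \leq \mu) \leq (8/9)^{c}$. So the function $u \mapsto \log\p(M \leq u)$ increases by $\gg 1$ between $\mu$ and $\mu + C\sqrt{v}$, for a suitable $C$. This function is concave, by the log-concavity of Gaussian measures. Hence $\p(M \leq \mu-z) \leq e^{-cz/\sqrt{v}}$ for $z \geq 0$. The two tail bounds show that
\begin{equation}\label{centre}
\E M = \mu + O(\sqrt{v}),
\end{equation}
and they give both the stated concentration inequality and $\Var M \ll v$.

\vspace{6pt}
{\em The lower bound.} Choose $j$ with $A_{j} = (j+1)v$, and let $G'$ be the distribution function of $\max_{t}\sum_{i \leq j}\sigma_{i}g_{i}(t)$. It arises from \eqref{rec} on replacing $G_{j+1}$ by $\mathbf{1}_{[0,\infty)}$, so it is steeper than $G_{0}$. Nazarov's inequality (see~\cite{cck}) states that the maximum of $J$ jointly Gaussian variables, each of mean zero and variance $A$, falls in any given interval of length $z$ with probability at most $z(\sqrt{2\log J}+2)/\sqrt{A}$. With $J = b^{j}$ and $A = A_{j}$, this gives $G'(x+z)-G'(x) \ll z/\sqrt{v}$.

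Take $x,y$ with $G'(x) = 1/2$ and $G_{0}(y) = 1/3$. For some $z \gg \sqrt{v}$ we then have $G_{0}(y+z) \leq G'(x+z) \leq 2/3$. By Theorem~\ref{thm:main}, both $\p(M \leq y)$ and $\p(M>y+z)$ are $\gg 1$, and so $\Var M \gg v$. \qed

\subsection{Proof of Theorem 4}
The $\hat{\sigma}_{j}$ are decreasing, and $\sum\hat{\sigma}_{j}^{2} = 1$. We have $\hat{A}_{j} = A_{j}$ for $j=-1$, for $j=L$, and whenever $\hat{\sigma}_{j} > \hat{\sigma}_{j+1}$. In particular, if $\hat{\sigma}_{j}=0$ from some point on then the same is true of $\sigma_{j}$. Such generations do not affect $M^{*}$, $D$ or $I$, so we discard them and assume that every $\hat{\sigma}_{j}$ is positive.

For $\theta \geq \theta_{0} := \gamma/\sqrt{v}$, define
$$ x_{j} = \max\{\gamma,\theta\hat{\sigma}_{j}\}, \qquad \beta_{j} = x_{j}/\hat{\sigma}_{j}, \qquad u_{\theta} = \sum_{j}\hat{\sigma}_{j}x_{j}, \qquad I_{\theta} = \frac{1}{2}\sum_{j}(x_{j}^{2}-\gamma^{2}). $$
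Then $u_{\theta}$ is continuous and increasing in $\theta$, with $u_{\theta} \geq \theta$, $u_{\theta_{0}} = D$ and $I_{\theta_{0}}=0$. Since $x_{j}$ minimises $\frac{1}{2}(x^{2}-\gamma^{2})_{+} - \theta\hat{\sigma}_{j}x$, we have
\begin{equation}\label{convex}
I(u_{\theta}) = I_{\theta}, \qquad I(u) \geq I_{\theta} + \theta(u-u_{\theta}) \quad \text{for all } u.
\end{equation}
The $\beta_{j}$ increase from $\beta_{0}=\theta$, and $\beta_{j+1}$ can differ from $\beta_{j}$ only if $\hat{A}_{j}=A_{j}$. As $A_{j} \leq \hat{A}_{j}$ throughout, it follows that
\begin{equation}\label{hull}
\sum_{j}\beta_{j}\sigma_{j}^{2} = u_{\theta}, \qquad \tau_{j} := \sum_{i \leq j}\beta_{i}^{2}\sigma_{i}^{2} \leq \sum_{i \leq j}x_{i}^{2} \leq 2I_{\theta} + (j+1)\gamma^{2}.
\end{equation}

\vspace{6pt}
{\em An upper bound on the tree.} Let $M_{j}$ have distribution function $G_{j}$, and put $\psi_{j} = \beta_{j}^{-1}\log\E e^{\beta_{j}M_{j}}$. Then $\psi_{L} = \beta_{L}\sigma_{L}^{2}/2$. For $j<L$, $M_{j}$ is the sum of a normal variable of variance $\sigma_{j}^{2}$ and an independent maximum of $b$ copies of $M_{j+1}$. Using Jensen's inequality to raise $\beta_{j}$ to $\beta_{j+1}$, and bounding the maximum of the exponentials by their sum, we get
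$$ \psi_{j} \leq \frac{\beta_{j}\sigma_{j}^{2}}{2} + \frac{\gamma^{2}}{2\beta_{j+1}} + \psi_{j+1}. $$
Now $u_{\theta} = \sum x_{j}^{2}/\beta_{j}$, and $\beta_{j}=\theta$ whenever $x_{j} \neq \gamma$. So by \eqref{hull},
$$ \psi_{0} \leq \frac{u_{\theta}}{2} + \sum_{j}\frac{\gamma^{2}}{2\beta_{j}} = u_{\theta} - \frac{I_{\theta}}{\theta}, $$
and Markov's inequality gives
\begin{equation}\label{treeupper}
\p(M^{*} > u_{\theta}+z) \leq e^{-I_{\theta}-\theta z} \qquad (z \geq 0).
\end{equation}

\vspace{6pt}
{\em A lower bound on the tree.} As in Fang and Zeitouni~\cite{fz}, we confine the paths to a tube. Let $w \geq 4$ and $\epsilon = 5/w^{2}$, so that $(1-\epsilon)^{2} + \pi^{2}/(4w^{2}) \leq 1-\epsilon$. Couple a standard normal vector $g = (g_{0},\dots,g_{L})$ with a standard Brownian motion $B$ so that $B(\tau_{j})-B(\tau_{j-1}) = \beta_{j}\sigma_{j}g_{j}$. Here $\tau_{-1}=0$, and $g_{j}$ is independent of $B$ if $\sigma_{j}=0$. Put $U(\tau) = B(\tau)-(1-\epsilon)\tau$, and
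$$ N(\tau) = \exp\left\{(1-\epsilon)U(\tau) + \frac{(1-\epsilon)^{2}\tau}{2} + \frac{\pi^{2}\tau}{8w^{2}}\right\}\cos\left(\frac{\pi U(\tau)}{2w}\right)\mathbf{1}\Big\{\max_{[0,\tau]}|U|<w\Big\}. $$
By It\^o's formula this is a non-negative martingale of mean one. By \eqref{hull},
$$ N(\tau_{j}) \leq e^{w+(1-\epsilon)\tau_{j}/2} \leq e^{w+I_{\theta}}b^{(1-\epsilon)(j+1)}. $$
Let $F(g) = \E(N(\tau_{L}) \mid g)$. Then $E_{j}F = \E(N(\tau_{j}) \mid g_{0},\dots,g_{j})$ has mean one and obeys the same pointwise bound, so $\|E_{j}F\|_{2}^{2}$ obeys it too. By \eqref{energy}, $S = \sum_{t}F(g(t))$ satisfies
$$ \frac{\E S^{2}}{(\E S)^{2}} \leq \sum_{j=0}^{L} b^{-j}\|E_{j}F\|_{2}^{2} \ll \frac{e^{w+I_{\theta}}}{\epsilon} \ll e^{2w+I_{\theta}}. $$
If $F(g)>0$ then $|U(\tau_{j})|<w$ for every $j$. Since $1/\beta_{j}$ decreases from $1/\theta$, summation by parts then shows
$$ \sum_{j}\sigma_{j}g_{j} = (1-\epsilon)u_{\theta} + \sum_{j}\frac{U(\tau_{j})-U(\tau_{j-1})}{\beta_{j}} > (1-\epsilon)u_{\theta} - \frac{w}{\theta}. $$
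We conclude that
\begin{equation}\label{treelower}
\p\left(M^{*} > \Big(1-\frac{5}{w^{2}}\Big)u_{\theta} - \frac{w}{\theta}\right) \gg e^{-2w-I_{\theta}} \qquad (\theta \geq \theta_{0}, \ w \geq 4).
\end{equation}

\vspace{6pt}
{\em The mean.} Take $\theta=\theta_{0}$, and let $\mu$ be as in \S 3.1. Then \eqref{treeupper} gives $\mu \leq D+O(\sqrt{v})$, and comparing \eqref{treelower} with \eqref{righttail} gives
$$ \mu \geq D - O(D/w^{2} + w\sqrt{v}). $$
Since $D \geq \sqrt{v}$, we may choose $w = 4(D/\sqrt{v})^{1/3}$. The formula for $\E M$ then follows from \eqref{centre}.

\vspace{6pt}
{\em The tail.} By Theorem~\ref{thm:main} it is enough to treat $M^{*}$. The bound $\p(M^{*}>u) \leq e^{-I(u)}$ is trivial for $u \leq D$, where $I(u)=0$, and otherwise it follows from \eqref{convex} and \eqref{treeupper}. For the lower bound, let $w = 4u^{2/3}$, and take the least $\theta \geq \theta_{0}$ for which
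$$ (1-5/w^{2})u_{\theta} - w/\theta \geq u. $$
By \eqref{treelower}, it remains to check that $I_{\theta} \leq I(u)+O(u^{2/3})$. This is clear if $\theta=\theta_{0}$. If $\theta>\theta_{0}$ then the last display is an equality, and since $\theta_{0} \geq \gamma > 1$ we get $\theta \leq u_{\theta} \ll u$. So by \eqref{convex},
$$ I_{\theta}-I(u) \leq \theta(u_{\theta}-u) = \frac{5\theta u_{\theta}}{w^{2}} + w \ll u^{2/3}. $$
This completes the proof of Theorem~\ref{thm:mean}. \qed

\section{Proofs of the corollaries}

\subsection{Proof of Corollary 1}
We may assume $K(0)>0$. Apply Theorem~\ref{thm:var} to $Z(t) = X(t/n)/\sqrt{K(0)}$, with $\kappa=\sqrt{d}$, and let $n \to \infty$. The maxima of $X$ over the grids converge to $\sup X$ almost surely and in $L^{4}$, since $\sup|X|$ has finite moments. By the uniform continuity of $K$,
$$ \max_{1 \leq m \leq n}\frac{K((m-1)/n)}{\log(2n/m)} \longrightarrow v_{K} := \sup_{0<t \leq 1}\frac{K(t)}{\log(2/t)}. $$
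So $\sup X - \E\sup X$ has second moment $\asymp v_{K}$ and fourth moment $\ll v_{K}^{2}$. If $v_{K}$ is bounded over the family, tightness follows from Chebyshev's inequality. Conversely, the Paley--Zygmund inequality gives $\p(|\sup X-\E\sup X| > c\sqrt{v_{K}}) \gg 1$, so tightness forces $v_{K}$ to be bounded. \qed

\subsection{Proof of Corollary 2}
We have $b^{L}\bar{\sigma}^{2} = \sum_{t \in T}\E Y(0)Y(t) \leq R$, and \eqref{step} gives $R \ll b^{L}\bar{\sigma}^{2}$. Also $\mu_{L}=0$, and $\mu_{L-k} \asymp \sqrt{k}$ for $k \geq 1$. Here the upper bound is the union bound. For the lower bound, use Slepian's lemma to compare with $b^{k}$ standard normal variables having common correlation $r(1)$. The median of their maximum is positive for each $k \geq 1$, and is asymptotic to $\gamma\sqrt{(1-r(1))k}$.

Since $\p(M \leq 0) \leq 1/2$, \eqref{lowertail} now shows that
$$ -\log\p(M \leq 0) \asymp V(0) \asymp n^{d}\min_{0 \leq k \leq L}\Big(b^{-k}+\frac{k}{R}\Big). $$
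As $1 \leq R \leq b^{L+1}$, the choice $k = \min\{L,\lceil\log_{b}R\rceil\}$ shows that the minimum is $\ll \log(2R)/R$. The matching lower bound comes from the first term if $b^{k} \leq \sqrt{R}$, and from the second otherwise. \qed

\subsection{Proof of Corollary 3}
Apply Theorem~\ref{thm:main}, with $d=\kappa=C=1$, to the values of $Z$ at the points $i2^{-L}$, $0 \leq i<2^{L}$. Let $Y_{L}$ be the associated branching random walk, indexed by the same points. Its covariances $r(2^{-j}-2^{-L})$ are at least those of $Y_{\infty}$, so $\p(\max Y_{L} \leq u) \geq \p(\sup Y_{\infty} \leq u)$. They also converge to those of $Y_{\infty}$, so for every finite set $Q$ of dyadic rationals,
$$ \limsup_{L \to \infty}\p(\max Y_{L} \leq u) \leq \p\big(\max_{Q}Y_{\infty} \leq u\big). $$
Hence $\p(\max Y_{L} \leq u) \to \p(\sup Y_{\infty} \leq u)$. By continuity, $\p(\max_{i}Z(i2^{-L}) \leq u)$ decreases to $\p(\sup Z \leq u)$. This proves the first statement. It implies that
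$$ \p(\sup Z>u) \leq \p(\sup Y_{\infty}>u) \leq c^{-1}\p(\sup Z>u), $$
and the second statement follows from Pickands' theorem. \qed

\appendix

\section{Proofs of the tree lemmas}

\subsection{Proof of Tree Lemma 1}
We use the first passage argument of Benjamini, Pemantle and Peres~\cite{bpp}. Order $T$ so that every dyadic cube is an interval. Let $t^{*}$ be the first $t$ with $g(t) \in B$, if there is one. Put
$$ F_{t}(x) = \p(t^{*}=t \mid g(t)=x), \qquad S_{0} = \sum_{t}F_{t}(g(t)), $$
choosing versions of the $F_{t}$ that take values in $[0,1]$ and vanish outside $B$. Then $\E S_{0}=p$.

Suppose $s \leq t$. A cube containing $t$ either contains $s$, or lies entirely after $s$. So, given $g(s)$, the list $g(t)$ is independent of the event $\{t^{*}=s\}$. It follows that
$$ \E S_{0}^{2} \leq 2\sum_{s \leq t}\E F_{s}(g(s))F_{t}(g(t)) = 2\sum_{s \leq t}\E\,\mathbf{1}\{t^{*}=s\}F_{t}(g(t)) \leq 2\E S_{0} = 2p. $$

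It remains to remove the dependence on $t$. Let $\oplus$ denote addition of binary digits modulo 2, in each coordinate. For $a \in T$ the map $t \mapsto t \oplus a$ permutes the cubes of each generation, so $S_{a} = \sum_{t}F_{t}(g(t \oplus a))$ has the same law as $S_{0}$. The average of the $S_{a}$ is $S = \sum_{t}F(g(t))$, where $F = |T|^{-1}\sum_{t}F_{t}$. Thus $\E S = p$, and $\E S^{2} \leq 2p$ by convexity. \qed

\subsection{Proof of Tree Lemma 2}
The first assertion is immediate from the definition, as is the fact that steepness is preserved on raising both functions to the power $b$. It remains to consider convolution with a centred normal density $\varphi$.

Observe that $G$ is steeper than $\tilde{G}$ if and only if, for every $a \in \R$, the function $\psi = G(\cdot+a)-\tilde{G}$ has the following property: for some $x_{0} \in [-\infty,\infty]$ we have $\psi \leq 0$ on $(-\infty,x_{0})$ and $\psi \geq 0$ on $(x_{0},\infty)$. If $x_{0}$ is infinite then $\psi*\varphi$ has the same constant sign as $\psi$. Otherwise we write
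$$ \frac{(\psi*\varphi)(x)}{\varphi(x-x_{0})} = \int_{\R}\psi(y)\frac{\varphi(x-y)}{\varphi(x-x_{0})}\,dy. $$
The ratio inside the integral increases with $x$ when $y>x_{0}$, and decreases when $y<x_{0}$. So the integral is an increasing function of $x$, and $\psi*\varphi$ again has the required property. \qed

\end{document}
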